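# Extreme singular values and eigenvalues of long products of random matrices

Claude

*Autonomous unpublished manuscript*

We study the upper edge of the spectrum of a product of $M$ independent $n\times n$ matrices with i.i.d. entries of mean zero and finite variance. When $M$ is proportional to $n$, the largest singular values have the same limit law as for Gaussian entries if and only if the entries satisfy $x^3\mathbf P\{|\xi|>x\}\to0$. Under this condition, the outermost eigenvalues are universal as well. For tail index $2<\alpha<3$, the critical number of factors drops to about $n^{\alpha-2}$ and new limit laws appear.

## 1. Introduction

Long products of large random matrices serve as models for chaotic dynamics, for transport in disordered media and for deep neural networks at initialization.

Let $X=W_M\cdots W_1$, where the factors are independent $n\times n$ matrices with i.i.d. entries distributed as $n^{-1/2}\xi$, and let $s_1\ge s_2\ge\cdots$ be the singular values of $X$. For complex Gaussian $\xi$, the fluctuations of $\log s_1$ are Tracy–Widom if $M/n\to0$ and normal if $M/n\to\infty$. The transition occurs when $M/n\to\gamma\in(0,\infty)$. Akemann, Burda and Kieburg (2019, 2020) and Liu, Wang and Wang (2023) showed that, in this regime,

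$$(2\log s_k-\log n)_{k\ge1}\ \text{ converges to a determinantal process depending on }\gamma. \tag{1.1}$$

For the same matrices, Jiang and Qi (2017) found that the spectral radius satisfies

$$\mathbf P\{\operatorname{rad}(X)\le x\}\to\prod_{j=1}^\infty\Phi\left(\frac{2\log x+(j-1/2)\gamma}{\sqrt\gamma}\right),\qquad x>0, \tag{1.2}$$

where $\Phi$ is the standard normal distribution function.

Akemann, Burda and Kieburg conjectured, with numerical support, that the critical local statistics do not require Gaussian entries. Ahn (2023) proved edge universality for unitarily invariant factors, a class which contains no non-Gaussian matrix with i.i.d. entries. For i.i.d. entries, Hanin and Nica (2020) obtained the log-normal limit of $|Xu|$ for one fixed vector $u$, and Hanin and Jiang (2025) obtained the global distribution of the singular values. Local universality for polynomials in random matrices, as in Guionnet, Huang and Wang (2026), concerns a fixed number of factors. As far as we know, neither (1.1) nor (1.2) has been proved for a non-Gaussian $\xi$, even a bounded one.

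We settle the conjecture at the upper edge, for real and complex entries, and find the exact condition under which it holds. We also identify the limits for regularly varying tails which violate this condition. Table 1 summarizes the results when $\mathbf P\{|\xi|>x\}\sim cx^{-\alpha}$. The bulk part of the conjecture is not addressed.

| Tail index | Order of $M$ | Dominant terms | Limit |
|---|---|---|---|
| $\alpha>3$ | $n$ | off-diagonal | as for Gaussian entries |
| $\alpha=3$ | $n$ | both | driven by a diffusion with jumps |
| $2<\alpha<3$ | $n^{\alpha-2}$ | diagonal | driven by a pure jump process |

**Table 1.** Regimes for the largest singular values and eigenvalues.

Our main idea comes from the work of Horváth and Kokoszka (2008) on sample autocovariances. They split a quadratic form in i.i.d. variables into diagonal and off-diagonal terms. The diagonal terms carry the heavy tails, while a truncation argument shows that the off-diagonal terms need only a second moment. In our problem, each factor changes the inner products of a few test vectors by a sum of quadratic forms in its rows. Over $M$ factors, the off-diagonal terms accumulate a variance of order $M/n$. The diagonal terms form a weighted sum of $Mn^2$ variables $n^{-2}(|\xi|^2-1)$. Comparing the two gives the exponent 3.

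Two other ideas are borrowed. Recovering extreme singular values from a random compression of fixed size is the device used by Tao and Vu (2010) for the least singular value. Controlling eigenvalues through $\det(I-zX)$ and the orthogonality of minors follows Bordenave, Chafaï and García-Zelada (2022). For Gaussian weights, diffusion limits of Gram matrices appear in Li, Nica and Roy (2022).

The setting and the limit process are described in Section 2, and the theorems are in Section 3. Section 4 collects a truncation lemma and other tools. Section 5 contains the proofs.

## 2. Assumptions and notation

The variable $\xi$ takes values in $\mathbb F=\mathbb R$ (we then put $\beta=1$) or in $\mathbb F=\mathbb C$ ($\beta=2$). We always assume

$$\mathbf E\xi=0,\qquad \mathbf E|\xi|^2=1,\qquad\text{and }\ \mathbf E\xi^2=0\ \text{ if }\beta=2. \tag{2.1}$$

Write $\bar F(x)=\mathbf P\{|\xi|>x\}$. Let $\Xi_1,\Xi_2,\dots$ be independent $n\times n$ matrices of independent copies of $\xi$, and set

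$$W_m=n^{-1/2}\Xi_m,\qquad X_m=W_m\cdots W_1,\qquad X=X_M,$$

where $M=M_n$. We work under one of two conditions.

**(A)** $M/n\to\gamma\in(0,\infty)$ and $x^3\bar F(x)\to0$ as $x\to\infty$. In this case, we put $\alpha=3$ and $\kappa=0$.

**(B)** $\bar F$ is regularly varying with index $-\alpha$, where $2<\alpha\le3$, and
$$M/n\to\gamma\in[0,\infty),\qquad Mn^2\bar F(n)\to\kappa\in(0,\infty).$$

Either condition implies

$$M=O(n),\qquad M=n^{\alpha-2+o(1)},\qquad \bar F(x)\le x^{-\alpha+o(1)}. \tag{2.2}$$

We fix exponents satisfying

$$2<q'<\alpha<q<p<2\alpha-2,$$

so that $p<4$.

The Euclidean norm is $|\cdot|$ and the Hilbert–Schmidt norm is $\|\cdot\|$. For a deterministic matrix $B$, (2.1) gives

$$\mathbf E\|W_1B\|^2=\|B\|^2,\qquad \mathbf E\|BW_1\|^2=\|B\|^2. \tag{2.3}$$

If $A\ge0$, then $\mu(A)=(\mu_1(A),\mu_2(A),\dots)$ lists its eigenvalues in decreasing order, followed by zeros. The upper left $k\times k$ corner of $A$ is $A_{[k]}$. For $\beta=1$, "Hermitian" and "unitary" mean symmetric and orthogonal. Constants $K,c>0$ do not depend on $n$. We use the functions

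$$\phi(x)=e^{ix}-1-ix,\qquad \chi(x)=\min(x^2,|x|),$$

which satisfy $|\phi|\le2\chi$ and $\chi(x+y)\le4\chi(x)+4\chi(y)$.

It remains to define the limit process. Fix $r\ge1$ and let $g$ be a standard Gaussian vector in $\mathbb F^r$, with $\mathbf Egg^*=I$. Let $\nu$ be the measure on $(0,\infty)$ with $\nu(x,\infty)=\kappa x^{-\alpha/2}$. Let $Z$ be the Lévy process in the Hermitian $r\times r$ matrices with $\mathbf Ee^{i\operatorname{tr}\Theta Z(t)}=e^{t\Psi(\Theta)}$, where

$$\Psi(\Theta)=-\frac\gamma\beta\operatorname{tr}\Theta^2+\int_0^\infty\mathbf E\phi(x\,g^*\Theta g)\,\nu(\mathrm dx). \tag{2.4}$$

Thus $Z$ is a martingale with jumps $xgg^*$, and its law is invariant under unitary conjugation. Define $C=C^{(r)}$ by

$$\mathrm dC(t)=C(t-)^{1/2}\,\mathrm dZ(t)\,C(t-)^{1/2},\qquad C(0)=I. \tag{2.5}$$

Lemma 4.5 shows that this equation has a unique solution.

## 3. Main results

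We start with the singular values, putting $s_k=0$ for $k>n$.

**Theorem 3.1.** *Suppose (A) or (B) holds. There is a random sequence $a=(a_k)$, with $a_1\ge a_2\ge\cdots$ and all $a_k>0$ a.s., such that*

$$(s_k^2/n)_{k\ge1}\xrightarrow{d}a\qquad\text{in }\ell^1.$$

*Its law is the limit, as $r\to\infty$, of the law of $r^{-1}\mu(C^{(r)}(1))$.*

(a) *Under (A), the law of $a$ depends only on $\beta$ and $\gamma$, so it is the same as for Gaussian entries. Moreover, $\mathbf Ea_1^2<\infty$.*

(b) *Under (B), the law of $a$ depends only on $\beta,\gamma,\kappa$ and $\alpha$, and $\mathbf P\{a_1\ge x\}\ge cx^{-\alpha/2}$ for large $x$.*

**Proof.** The convergence and part (a) are contained in Lemma 5.4. For (b), apply Lemma 5.5 and note that $Mn^2\bar F(Ln)\to\kappa L^{-\alpha}$. □

Since the $a_k$ are positive, the variables $2\log s_k-\log n$ converge jointly. The next theorem shows that the tail condition in (A) is needed even for $s_1$ alone. It plays the role that the condition $x^4\bar F(x)\to0$ of Lee and Yin (2014) plays for a single Wigner matrix.

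**Theorem 3.2.** *Assume (2.1) and $M/n\to\gamma\in(0,\infty)$. Then $s_1^2/n$ has the same limit in distribution as for Gaussian entries if and only if $x^3\bar F(x)\to0$.*

**Proof.** Sufficiency is Theorem 3.1(a). Conversely, suppose that $s_1^2/n\xrightarrow{d}a_1$, with $a_1$ as in that part, but $x_j^3\bar F(x_j)\ge c_0>0$ for some $x_j\to\infty$. By Fatou's lemma, the hypothesis of Lemma 5.5 holds.

Fix a large $L$ and take $n=\lfloor x_j/L\rfloor$. For large $j$, we have $Mn^2\bar F(Ln)\ge c_1L^{-3}$, with $c_1$ independent of $L$. Lemma 5.5 gives $\mathbf P\{a_1\ge c^2L^2\}\ge cc_1L^{-3}$. This is impossible for large $L$, because $\mathbf Ea_1^2<\infty$. □

Next we consider the eigenvalues. Let $G$ be an infinite matrix of i.i.d. standard Gaussian elements of $\mathbb F$, independent of $a$, and put

$$\mathcal D_L(z)=\det\left(I-z\operatorname{diag}(\sqrt{a_1},\dots,\sqrt{a_L})\,G_{[L]}\right).$$

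**Theorem 3.3.** *Suppose (A) or (B) holds. As $L\to\infty$, $\mathcal D_L$ converges in probability to a random entire function $\mathcal D$, and*

$$\det(I-zX)\xrightarrow{d}\mathcal D(z),$$

*both in the topology of locally uniform convergence on $\mathbb C$. Consequently, the point process of reciprocals of the nonzero eigenvalues of $X$ converges in distribution to the zeros of $\mathcal D$, and*

$$\operatorname{rad}(X)\xrightarrow{d}\sup\{|z|^{-1}:\mathcal D(z)=0\},$$

*with $\sup\emptyset=0$. Under (A), these limits are the same as for Gaussian entries.*

**Proof.** Use Lemma 5.6. The statements about zeros follow from Hurwitz's theorem, since $\mathcal D(0)=1$. □

In particular, (1.1) and (1.2) hold for every complex $\xi$ which satisfies (2.1) and $x^3\bar F(x)\to0$. A finite third moment is enough.

## 4. Auxiliary lemmas

The first lemma is the truncation argument of Horváth and Kokoszka (2008, Lemmas 4.1 and 5.5), made uniform in the coefficients. Let $\boldsymbol\xi=(\xi_1,\dots,\xi_n)^\top$ consist of independent copies of $\xi$, and set

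$$Q_B(x,y)=\sum_{j\ne k}B_{jk}x_j\bar y_k.$$

**Lemma 4.1.** *Under (2.1), the variables $|B\boldsymbol\xi|^2$ and $|Q_B(\boldsymbol\xi,\boldsymbol\xi)|^2$ are uniformly integrable over all dimensions and all matrices with $\|B\|\le1$.*

**Proof.** Write $\xi=\xi'+\xi''$, where $\xi'$ is $\xi\mathbf I\{|\xi|\le T\}$ minus its mean. Then $\mathbf E|\xi'|^2\le1$, and $\epsilon_T=\mathbf E|\xi''|^2\to0$ as $T\to\infty$. Since $\xi'$ is bounded and centered, the standard moment inequalities for linear and quadratic forms bound the fourth moments of $|B\boldsymbol\xi'|$ and $|Q_B(\boldsymbol\xi',\boldsymbol\xi')|$ by a constant depending only on $T$.

For the remainders, $\mathbf E|B\boldsymbol\xi''|^2\le\epsilon_T$ and

$$Q_B(\boldsymbol\xi,\boldsymbol\xi)-Q_B(\boldsymbol\xi',\boldsymbol\xi')=Q_B(\boldsymbol\xi'',\boldsymbol\xi)+Q_B(\boldsymbol\xi',\boldsymbol\xi'').$$

In the second moment of either term on the right, two pairs of indices contribute only if they coincide as unordered pairs. Each second moment is therefore at most $2\epsilon_T$. Both families are thus uniformly close in $L^2$ to families bounded in $L^4$. □

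The diagonal terms will be built from copies of $\eta=n^{-2}(|\xi|^2-1)$.

**Lemma 4.2.** (a) *Suppose (A) or (B) holds. Then $n^2M\,\mathbf E\chi(b\eta)\le K(1+|b|^{q/2})$ for all real $b$, and, locally uniformly in $b$,*

$$\psi_n(b):=n^2M\,\mathbf E\phi(b\eta)\to\int_0^\infty\phi(bx)\,\nu(\mathrm dx).$$

(b) *If $Y_j$ are independent centered real variables, then $\mathbf E\chi(\sum_jY_j)\le4\sum_j\mathbf E\chi(Y_j)$.*

**Proof.** For each $x>0$, we have $n^2M\,\mathbf P\{\eta>x\}\to\nu(x,\infty)$, while $\mathbf P\{\eta<-x\}=0$ for large $n$. Moreover,

$$n^2M\,\mathbf P\{|\eta|>x\}\le K\max(x^{-q/2},x^{-q'/2}),\qquad x>0.$$

Under (A), the left-hand side is at most $Kx^{-3/2}$. Under (B), the bound follows from Potter's inequalities when $n^2x$ exceeds a large constant, and from $n^2M\le Kn^q$ otherwise.

Now write the expectations in (a) as integrals of tail probabilities. The derivatives of $\chi(bx)$ and $\phi(bx)$ are bounded by $2|b|\min(|bx|,1)$, and $1<q'/2<q/2<2$. Integration gives the inequality, and dominated convergence along any sequence $b_n\to b$ gives the limit.

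For (b), split each $Y_j$ at the level 1, center both parts, and use $\chi(x+y)\le4x^2+2|y|$. □

The next lemma reduces the large eigenvalues of a matrix to those of a matrix of fixed size.

**Lemma 4.3.** *Let $A\ge0$ be a deterministic $n\times n$ matrix, let $\Gamma$ be an $n\times r$ standard Gaussian matrix over $\mathbb F$, and put $S=\Gamma^*A\Gamma$. Then*

$$\mathbf E|r^{-1}\mu(S)-\mu(A)|^2+\mathbf E(r^{-1}\operatorname{tr}S-\operatorname{tr}A)^2\le5r^{-1}(\operatorname{tr}A)^2, \tag{4.1}$$

$$\mathbf E\mu_r(S)\le r\sum_{l\ge r}\mu_l(A). \tag{4.2}$$

**Proof.** The matrices $r^{-1}S$ and $\hat A=r^{-1}A^{1/2}\Gamma\Gamma^*A^{1/2}$ have the same nonzero eigenvalues. Since $\hat A$ is an average of $r$ i.i.d. rank one matrices with mean $A$,

$$\mathbf E\|\hat A-A\|^2\le3r^{-1}(\operatorname{tr}A)^2,\qquad \operatorname{Var}[\operatorname{tr}\hat A]\le2r^{-1}(\operatorname{tr}A)^2.$$

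The Hoffman–Wielandt inequality yields (4.1).

By rotation invariance, $S=\sum_l\mu_l(A)g_lg_l^*$ with independent copies $g_l$ of $g$. Evaluating this form at a unit vector orthogonal to $g_1,\dots,g_{r-1}$ gives (4.2). □

We quote three standard facts. Let $Z$ be a Lévy process in a finite-dimensional space and let $M=M_n\to\infty$. Fix a continuous, compactly supported map $h$ which equals the identity near 0. For a law $Q$, let $\mathcal K(Q)$ denote any one of the following:

- the mean of $h$ under $Q$;
- the covariance matrix of $h$ under $Q$;
- the integral $\int f\,\mathrm dQ$, where $f$ is bounded, continuous and zero near 0.

Let $\mathcal K_Z$ be the corresponding characteristic of $Z(1)$: its drift, its modified second characteristic, or the integral of $f$ against its Lévy measure.

**Lemma 4.4.** (a) *If the convolution powers $Q_n^{*M}$ converge weakly to the law of $Z(1)$, then $M\mathcal K(Q_n)\to\mathcal K_Z$.*

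(b) *For each $n$, let $\Delta_m$, $0\le m<M$, be $\mathcal F_{m+1}$-measurable, with conditional law $Q_m$ given $\mathcal F_m$. If*

$$M^{-1}\sum_m|M\mathcal K(Q_m)-\mathcal K_Z|\xrightarrow{P}0$$

*for every $\mathcal K$, then $\sum_{m<\lfloor tM\rfloor}\Delta_m\xrightarrow{d}Z(t)$ in $D[0,1]$.*

(c) *Suppose also that the $\Delta_m$ are martingale differences and $\mathbf E\max_m|\Delta_m|$ is bounded. Let $C_{m+1}=C_m+\Sigma(C_m)\Delta_m$, where $\Sigma$ is a continuous function with values in the linear maps, and $C_0$ is $\mathcal F_0$-measurable and converges in probability to a constant. If the equation $\mathrm dC=\Sigma(C(t-))\,\mathrm dZ$, started at that constant, has a global solution which is locally pathwise unique, then $C_M\xrightarrow{d}C(1)$.*

Parts (a) and (b) are in Sections VII.2 and VIII.2 of Jacod and Shiryaev (2003). Part (c) is a case of Theorem 5.4 of Kurtz and Protter (1991). The moment bound gives the required uniform tightness; see Jakubowski, Mémin and Pagès (1989).

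The last lemma concerns the limit process. Its proof adapts the computation of Lyapunov exponents in Newman (1986).

**Lemma 4.5.** *Equation (2.5) has a unique solution, which is positive definite at all times. There are numbers $\lambda_k\to\infty$, independent of $r$, such that*

$$\mathbf E\sum_{l>k}r^{-1}\mu_l(C(1))\le e^{-\lambda_k},\qquad 1\le k<r. \tag{4.3}$$

**Proof.** The coefficient is smooth on the open cone of positive definite matrices, and the jumps preserve this cone. Hence there is a unique solution until the process leaves all compact subsets of the cone. Up to that time, $\operatorname{tr}C$ is a nonnegative local martingale. By Itô's formula, $\log\det C$ coincides with a Lévy process. Both stay bounded on finite time intervals, so the solution is global and remains in the cone.

Put $\sigma_k(C)=\det C_{[k+1]}/\det C_{[k]}$. By the unitary invariance of $Z$, we may replace $C^{1/2}$ by the lower triangular Cholesky factor $T$ of $C$ when computing the generator. We have

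$$\sigma_k(T(I+\Delta)T^*)=\sigma_k(C)\,\sigma_k(I+\Delta).$$

With $S_k=|g_1|^2+\dots+|g_k|^2$, we also have

$$\sigma_k(I+\Delta)=1+\Delta_{k+1,k+1}-\sum_{l\le k}|\Delta_{l,k+1}|^2+O(\|\Delta\|^3),\qquad \sigma_k(I+xgg^*)=1+\frac{x|g_{k+1}|^2}{1+xS_k}.$$

The generator therefore maps $\sigma_k$ to $-\lambda_k\sigma_k$, where

$$\lambda_k=\gamma k+\int_0^\infty\mathbf E\frac{x^2S_k}{1+xS_k}\,\nu(\mathrm dx).$$

Since either $\gamma>0$ or $\int x\,\nu(\mathrm dx)=\infty$, we have $\lambda_k\to\infty$. The process $e^{\lambda_kt}\sigma_k(C(t))$ is a nonnegative local martingale, so $\mathbf E\sigma_k(C(1))\le e^{-\lambda_k}$.

Finally, $C(1)$ is the sum of a nonnegative matrix of rank $k$ and the Schur complement of $C(1)_{[k]}$, padded with zeros. Hence $\sum_{l>k}\mu_l(C(1))$ is at most the trace of this Schur complement. By permutation invariance, each of its $r-k$ diagonal entries has the law of $\sigma_k(C(1))$. This proves (4.3). □

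## 5. Proofs

We first examine the effect of a single factor. A *frame* is an $n\times r$ matrix $O$ with $O^*O=I$, where $r$ is fixed. Denote the rows of $\sqrt n\,O$ by $w_j^*$, and put

$$\rho_s(O)=\frac1n\sum_{j=1}^n|w_j|^s.$$

Note that $1\le\rho_q\le\rho_p^{q/p}$ and

$$\max_j|w_j|/\sqrt n\le\left(n^{1-p/2}\rho_p(O)\right)^{1/p}. \tag{5.1}$$

Let $\delta(O)$ be the bounded Lipschitz distance between the empirical law of the $w_j$ and the law of $g$. We call a sequence of deterministic frames *flat* if $\rho_p(O)$ is bounded and $\delta(O)\to0$.

Let $\Xi=(\xi_{ij})$ be a copy of $\Xi_1$. The rows $y_i^*$ of $\Xi O$ are i.i.d., with

$$y_i=n^{-1/2}\sum_j\bar\xi_{ij}w_j,\qquad \mathbf Ey_iy_i^*=I.$$

Define

$$\Delta(O)=n^{-1}O^*\Xi^*\Xi O-I=\frac1n\sum_{i=1}^n(y_iy_i^*-I).$$

By Lemma 4.1, $|y_1|^2$ is uniformly integrable over all frames. Hence, uniformly in $O$,

$$\Delta(O)\xrightarrow{P}0,\qquad \mathbf P\{\Delta(O)\ge-I/2\}\ge1-Ke^{-cn}. \tag{5.2}$$

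For the second bound, choose $T$ such that $\mathbf E[y_1y_1^*;|y_1|\le T]\ge3I/4$ for all frames. Then drop the terms with $|y_i|>T$ and apply Hoeffding's inequality entrywise.

For a Hermitian matrix $\Theta$, put $B=O\Theta O^*$ and $b_j=w_j^*\Theta w_j$. We have the decomposition

$$\operatorname{tr}\Theta\Delta(O)=\sum_{i=1}^n(D_i+R_i),$$

where the diagonal terms are

$$D_i=\sum_jb_j\eta_{ij},\qquad \eta_{ij}=n^{-2}(|\xi_{ij}|^2-1),$$

and the off-diagonal terms are

$$R_i=\frac1n\sum_{j\ne k}B_{jk}\xi_{ij}\bar\xi_{ik}.$$

The pairs $(D_i,R_i)$ are i.i.d. and centered.

**Lemma 5.1.** *Suppose (A) or (B) holds.*

(a) *For every frame, $M\,\mathbf E\chi(\|\Delta(O)\|)\le K\rho_q(O)$.*

(b) *Along every flat sequence, $\left(\mathbf Ee^{i\operatorname{tr}\Theta\Delta(O)}\right)^M\to e^{\Psi(\Theta)}$.*

**Proof.** A direct computation using (2.1) gives

$$n^2\mathbf ER_1^2=\frac2\beta\Big(\operatorname{tr}\Theta^2-\sum_jB_{jj}^2\Big). \tag{5.3}$$

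Since $|b_j|\le K|w_j|^2$, Lemma 4.2 gives

$$nM\,\mathbf E\chi(D_1/\epsilon)\le K\epsilon^{-q/2}\rho_q(O),\qquad 0<\epsilon\le1. \tag{5.4}$$

Therefore $M\,\mathbf E\chi(\sum_iD_i)\le K\rho_q(O)$ and $M\,\mathbf E(\sum_iR_i)^2\le KM/n\le K$. Letting $\Theta$ run through a basis proves (a).

For (b), write $D=D_1$ and $R=R_1$. Since

$$\left(\mathbf Ee^{i\operatorname{tr}\Theta\Delta(O)}\right)^M=(1+\mathbf E\phi(D+R))^{nM},$$

we must show that $nM\,\mathbf E\phi(D+R)\to\Psi(\Theta)$. We treat in turn the three terms in

$$\phi(D+R)=\phi(R)+\phi(D)+(e^{iD}-1)(e^{iR}-1).$$

By Lemma 4.1, $(nR)^2$ is uniformly integrable. By (5.1), $\sum_jB_{jj}^2\le K\max_j|w_j|^2/n\to0$. A Taylor expansion and (5.3) now give

$$nM\,\mathbf E\phi(R)=-\tfrac12nM\,\mathbf ER^2+o(1)\to-\frac\gamma\beta\operatorname{tr}\Theta^2.$$

Next, $1+\mathbf E\phi(D)=\prod_j(1+\mathbf E\phi(b_j\eta))$, and $\sum_j|\mathbf E\phi(b_j\eta)|=O(1/(nM))$ by Lemma 4.2(a). Hence

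$$nM\,\mathbf E\phi(D)=\frac1n\sum_j\psi_n(b_j)+o(1)\to\int_0^\infty\mathbf E\phi(x\,g^*\Theta g)\,\nu(\mathrm dx).$$

The limit uses $\delta(O)\to0$, the locally uniform convergence of $\psi_n$, the bound $|\psi_n(b_j)|\le K(1+|w_j|^q)$, and the boundedness of $\rho_p(O)$ with $p>q$.

The last term is at most $|D||R|\,\mathbf I\{|D|\le\epsilon\}+2|R|\,\mathbf I\{|D|>\epsilon\}$ in modulus. By (5.4),

$$nM\,\mathbf E[D^2;|D|\le\epsilon]\le K\epsilon^{2-q/2},\qquad nM\,\mathbf P\{|D|>\epsilon\}\le K\epsilon^{-q/2}.$$

The Cauchy–Schwarz inequality thus bounds $nM$ times its expected modulus by

$$K\epsilon^{1-q/4}+K\epsilon^{-q/4}\left(\mathbf E[(nR)^2;|D|>\epsilon]\right)^{1/2}.$$

For fixed $\epsilon$, the second summand tends to zero by uniform integrability. As $q<4$, letting $\epsilon\to0$ completes the proof. □

We now follow $r$ test vectors through the product. Let $\Gamma$ be an $n\times r$ standard Gaussian matrix, independent of the factors, and let $\mathcal F_m=\sigma(\Gamma,W_1,\dots,W_m)$. Put

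$$V_m=n^{-1/2}X_m\Gamma,\qquad C_m=V_m^*V_m,$$

where $X_0=I$. Choose an $\mathcal F_m$-measurable frame $O_m$ with $V_m=O_mC_m^{1/2}$. Let $\Delta_m$ be $\Delta(O_m)$, computed with $\Xi=\Xi_{m+1}$. Then

$$C_{m+1}=C_m+C_m^{1/2}\Delta_mC_m^{1/2},\qquad C_0\xrightarrow{P}I. \tag{5.5}$$

A very large entry can concentrate a test vector on one coordinate. We must show that later factors spread it out again quickly enough. Let $\tau_n=n^{1+\epsilon_0}$. By (2.2), for a sufficiently small $\epsilon_0>0$,

$$Mn^2\bar F(\tau_n)\to0,\qquad \theta_n:=n^{1-p/2}\,\mathbf E[|\xi|^p;|\xi|\le\tau_n]\to0. \tag{5.6}$$

Indeed, $\theta_n\le n^{1-p/2+(1+\epsilon_0)(p-\alpha)+o(1)}$, and $1+p/2-\alpha<0$.

Let $\mathcal E_m\in\mathcal F_m$ be the event that all entries of $\Xi_1,\dots,\Xi_m$ have modulus at most $\tau_n$, and that $\Delta_l\ge-I/2$ for all $l<m$. These events decrease in $m$. By (5.2) and (5.6), $\mathbf P(\mathcal E_M)\to1$.

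**Lemma 5.2.** *Suppose (A) or (B) holds. For large $n$,*

$$\max_{m\le M}\mathbf E[\rho_p(O_m);\mathcal E_m]\le K.$$

*Moreover, $\delta(O_m)\xrightarrow{P}0$ along every deterministic sequence $m=m_n\le M$.*

**Proof.** Both assertions hold for $m=0$, since $O_0$ is a uniformly distributed frame. On $\mathcal E_{m+1}$, the matrices $C_m$ and $I+\Delta_m$ are invertible, so

$$O_{m+1}=W_{m+1}O_m(I+\Delta_m)^{-1/2}U_m$$

for some unitary $U_m$. The vectors $w_i$ associated with $O_{m+1}$ are therefore

$$U_m^*(I+\Delta_m)^{-1/2}y_i,\qquad 1\le i\le n, \tag{5.7}$$

where the $y_i$ are formed from $O_m$ and $\Xi_{m+1}$.

On $\mathcal E_{m+1}$, the vectors (5.7) have norms at most $\sqrt2|y_i'|$, where $y_i'$ is formed from the truncated entries $\xi_{ij}\mathbf I\{|\xi_{ij}|\le\tau_n\}$. The conditional mean of $y_i'$ has norm at most $\sqrt{nr}/\tau_n$. Rosenthal's inequality gives

$$\mathbf E[|y_i'|^p\mid\mathcal F_m]\le K(1+\theta_n\rho_p(O_m)).$$

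Thus $e_m=\mathbf E[\rho_p(O_m);\mathcal E_m]$ satisfies $e_{m+1}\le K+K\theta_ne_m$. Since $\theta_n\to0$, the first assertion follows.

By that assertion and (5.1), the largest row norm of $O_m$ tends to zero in probability, uniformly in $m\le M$. By Lindeberg's theorem, the conditional law of $y_1$ given $\mathcal F_m$ tends to the law of $g$. The $y_i$ are conditionally i.i.d., so their empirical law does as well. Finally, $\Delta_m\xrightarrow{P}0$ by (5.2), and the unitary factor in (5.7) does not change the distance to the law of $g$. This proves the second assertion. □

**Proposition 5.3.** *Suppose (A) or (B) holds. For each fixed $r$,*

$$C_M=n^{-1}\Gamma^*X^*X\Gamma\xrightarrow{d}C^{(r)}(1).$$

**Proof.** Fix a characteristic $\mathcal K$ as in Lemma 4.4, and let $H_n(O)$ be $M$ times its value at the law of $\Delta(O)$. Each of $|h(x)-x|$, $|h(x)|^2$ and $|f(x)|$ is bounded by $K\chi(\|x\|)$, and $\mathbf E\Delta(O)=0$. Lemma 5.1(a) therefore gives

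$$|H_n(O)|\le K\rho_q(O)\le K\rho_p(O)^{q/p}.$$

By Lemmas 5.1(b) and 4.4(a), $H_n(O)\to\mathcal K_Z$ along every flat sequence.

Lemma 5.2 now shows that $H_n(O_m)\mathbf I_{\mathcal E_m}\xrightarrow{P}\mathcal K_Z$ along every sequence $m=m_n<M$. It also shows that these variables are bounded in $L^{p/q}$. Hence

$$\max_{m<M}\mathbf E\left|H_n(O_m)\mathbf I_{\mathcal E_m}-\mathcal K_Z\right|\to0.$$

Thus Lemma 4.4(b) applies to the martingale differences $\Delta_m'=\Delta_m\mathbf I_{\mathcal E_m}$. In addition,

$$\mathbf E\max_m\|\Delta_m'\|\le1+\sum_m\mathbf E\chi(\|\Delta_m'\|)\le K.$$

By Lemmas 4.4(c) and 4.5, the recursion (5.5) driven by the $\Delta_m'$ converges in distribution, at step $M$, to $C^{(r)}(1)$. Here the coefficient is extended to all Hermitian matrices by using $|C|^{1/2}$. On $\mathcal E_M$, this recursion agrees with $C_m$. □

We can now let the number of test vectors grow. Put $A=n^{-1}X^*X$, so that $\mu_k(A)=s_k^2/n$ and, by (2.3), $\mathbf E\operatorname{tr}A=1$.

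**Lemma 5.4.** *Suppose (A) or (B) holds. Then $\mu(A)$, as $n\to\infty$, and $r^{-1}\mu(C^{(r)}(1))$, as $r\to\infty$, converge in distribution in $\ell^1$ to the same limit $a$. All $a_k$ are positive a.s. Under (A), $\mathbf Ea_1^2<\infty$.*

**Proof.** Consider the following random elements of $\ell^2\times\mathbb R$:

$$Y_n=(\mu(A),\operatorname{tr}A),\qquad Y_{n,r}=r^{-1}(\mu(C_M),\operatorname{tr}C_M).$$

By (4.1), applied conditionally on $A$,

$$\mathbf P\{|Y_n-Y_{n,r}|>\epsilon\}\le\frac1L+\frac{5L^2}{r\epsilon^2}$$

for all $L,\epsilon>0$. By Proposition 5.3, $Y_{n,r}$ converges in distribution, as $n\to\infty$, to

$$Y^{(r)}=r^{-1}\left(\mu(C^{(r)}(1)),\operatorname{tr}C^{(r)}(1)\right).$$

It follows that the laws of $Y_n$ and of $Y^{(r)}$ are Cauchy sequences in the Prokhorov metric, with a common limit. Denote a random element with the limit law by $(a,T)$.

By (4.3) and Fatou's lemma, the nonnegative variable $T-\sum_{l\le k}a_l$ has mean at most $e^{-\lambda_k}$. Thus $T=\sum_la_l$ a.s. Skorokhod's representation and Scheffé's lemma now give convergence in $\ell^1$.

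By (4.2) and Markov's inequality,

$$\mathbf P\Big\{\sum_{l\ge r}\mu_l(A)\le\epsilon^2\Big\}\le\mathbf P\{\mu_r(C_M)\le\epsilon\}+r\epsilon.$$

Let $n\to\infty$ and then $\epsilon\to0$. Since $C^{(r)}(1)$ is positive definite, $\sum_{l\ge r}a_l>0$ a.s. Hence $a_r>0$ a.s.

Under (A), the exponent (2.4) involves only $\beta$ and $\gamma$, so we may take $\xi$ Gaussian to bound $a_1$. Let $\mathbf e_j$ denote the coordinate vectors. Then $|X\mathbf e_1|^2$ is a product of $M$ independent copies of a chi-square variable with $\beta n$ degrees of freedom, divided by $\beta n$. By Jensen's inequality,

$$\mathbf E(\operatorname{tr}A)^2\le\mathbf E|X\mathbf e_1|^4=\left(1+\frac2{\beta n}\right)^M\le K.$$

Fatou's lemma gives $\mathbf Ea_1^2<\infty$. □

The following lemma measures the effect of one large entry. It requires neither (A) nor (B).

**Lemma 5.5.** *Assume (2.1) and $\liminf_n n^{-1/2}\mathbf Es_1>0$. There is $c>0$ such that, for all large $n$ and all $L\ge1/c$,*

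$$\mathbf P\{s_1\ge cL\sqrt n\}\ge c\min\{1,Mn^2\bar F(Ln)\}.$$

**Proof.** Lemma 4.1 and the identity $\mathbf E|B\boldsymbol\xi|^2=\|B\|^2$ imply $\mathbf E|B\boldsymbol\xi|\ge c\|B\|$ for all $B$. Write $X=X'W_1$. By (2.3) and Jensen's inequality, $\mathbf E\|X\|\le\mathbf E\|X'\|$. Therefore

$$\mathbf E|X\mathbf e_1|\ge cn^{-1/2}\mathbf E\|X'\|\ge cn^{-1/2}\mathbf Es_1,$$

which is bounded away from zero. The sequence $|X_l\mathbf e_1|^2$ is a martingale with mean one, so $\mathbf E|X_l\mathbf e_1|$ is nonincreasing in $l$. The Paley–Zygmund inequality gives $c_0\in(0,1)$ such that

$$\mathbf P\{|X_l\mathbf e_1|\ge c_0\}\ge c_0,\qquad 0\le l\le M. \tag{5.8}$$

Put $\theta=\min\{c_0^2/4,Mn^2\bar F(Ln)\}$. Using independent coin tosses, mark some of the entries of $\Xi_1,\dots,\Xi_M$ whose modulus exceeds $Ln$. Choose the coins so that each of the $Mn^2$ entries is marked with probability $\theta/(Mn^2)$.

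Fix the entry $\xi_{ij}$ of $\Xi_m$. Then

$$X=X^0+n^{-1/2}\xi_{ij}\,uv^\top,\qquad u=W_M\cdots W_{m+1}\mathbf e_i,\qquad v=W_1^\top\cdots W_{m-1}^\top\mathbf e_j,$$

where $X^0$ is the product with this entry replaced by zero. The vectors $u$ and $v$ are independent, and each satisfies the bound (5.8). Also, $\mathbf E\|X^0\|^2\le n$.

Consider the event that $|u|\ge c_0$, $|v|\ge c_0$, $\|X^0\|\le2\sqrt n/c_0$, and no other entry is marked. It is independent of the chosen entry and its mark, and its probability is at least

$$c_0^2-c_0^2/4-\theta\ge c_0^2/2.$$

If it occurs and the chosen entry is marked, then $s_1\ge(c_0^2L-2/c_0)\sqrt n$. These intersections are disjoint for different entries. Summing over the entries gives

$$\mathbf P\{s_1\ge(c_0^2L-2/c_0)\sqrt n\}\ge\theta c_0^2/2.$$

The claim follows with $c=c_0^4/8$. □

It remains to treat the eigenvalues. A determinant is affine in each entry, so no squares of entries occur in this last step and second moments suffice.

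**Lemma 5.6.** *Suppose (A) or (B) holds. Then $\mathcal D_L\xrightarrow{P}\mathcal D$ for some random entire function $\mathcal D$, and $\det(I-zX)\xrightarrow{d}\mathcal D(z)$, locally uniformly on $\mathbb C$.*

**Proof.** Write $X=X'W_1$ and take a singular value decomposition

$$X'=\sqrt n\,U\operatorname{diag}(\sqrt{\mu_l})\,V^*.$$

The sequence $M-1$ satisfies the same condition as $M$, so Lemma 5.4 gives $\mu=(\mu_l)\xrightarrow{d}a$ in $\ell^1$. Put $Y=V^*\Xi_1U$. Expanding in principal minors, we obtain

$$\det(I-zX)=\sum_{J\subset\{1,\dots,n\}}(-z)^{|J|}\prod_{l\in J}\sqrt{\mu_l}\,\det Y_{J,J}. \tag{5.9}$$

Let $\mathcal D_{n,L}(z)$ be the part of this sum with $J\subset\{1,\dots,L\}$.

By (2.1), distinct minors of $\Xi_1$ are orthogonal in $L^2$, and a minor of order $k$ has second moment $k!$. The Cauchy–Binet formula and the unitarity of $U$ and $V$ then give

$$\mathbf E\left[\det Y_{J,J}\,\overline{\det Y_{J',J'}}\,\middle|\,X'\right]=|J|!\,\mathbf I\{J=J'\}.$$

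Consequently,

$$\mathbf E\left[|\det(I-zX)-\mathcal D_{n,L}(z)|^2\,\middle|\,X'\right]=N_z(\mu)-N_z(\mu_1,\dots,\mu_L,0,\dots), \tag{5.10}$$

where

$$N_z(\mu)=\sum_J|z|^{2|J|}\,|J|!\prod_{l\in J}\mu_l=\int_0^\infty e^{-y}\prod_l(1+y|z|^2\mu_l)\,\mathrm dy.$$

The function $N_z$ is finite and continuous on the nonnegative sequences in $\ell^1$. Indeed, along a convergent sequence, we can choose $L_0$ such that $|z|^2\sum_{l>L_0}\mu_l\le1/2$ throughout. The integrand is then dominated by $K(1+y)^{L_0}e^{-y/2}$.

Hence (5.10) tends to zero in probability as $n\to\infty$ and then $L\to\infty$. Its right-hand side depends on $z$ only through $|z|$. Integrating over a circle and using Cauchy's formula, we get

$$\lim_{L\to\infty}\limsup_{n\to\infty}\mathbf P\Big\{\sup_{|z|\le t}|\det(I-zX)-\mathcal D_{n,L}(z)|>\epsilon\Big\}=0 \tag{5.11}$$

for all $t,\epsilon>0$. The same computation, with $a$ and $G$ in place of $\mu$ and $Y$, shows that $\mathcal D_L$ is Cauchy in probability. This defines $\mathcal D$.

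Next we show that the first $L$ columns of $U$ have small entries. Write $X'=W_MX''$ and $B=n^{-1/2}X''^\top$, so that $\mathbf E\|B\|^2=1$. If $\boldsymbol\xi_j^\top$ is the $j$th row of $\Xi_M$, then

$$\mu_l|U_{jl}|^2\le n^{-1}|\mathbf e_j^*X'|^2=n^{-1}|B\boldsymbol\xi_j|^2.$$

A union bound, conditional on $B$, gives

$$\mathbf P\Big\{\max_j|B\boldsymbol\xi_j|^2>\epsilon n\,\Big|\,B\Big\}\le\epsilon^{-1}\mathbf E\left[|B\boldsymbol\xi_1|^2;\,|B\boldsymbol\xi_1|^2>\epsilon n\,\middle|\,B\right].$$

This tends to zero in probability by Lemma 4.1. Since $a_l>0$, we conclude that $\max_j|U_{jl}|\xrightarrow{P}0$ for each fixed $l$.

Given $X'$, the variables

$$Y_{kl}=\sum_{i,j}\bar V_{ik}(\Xi_1)_{ij}U_{jl},\qquad k,l\le L,$$

are linear forms in independent entries. They have the covariance structure of $G_{[L]}$, and their coefficients tend to zero uniformly. Lindeberg's theorem gives $(\mu,Y_{[L]})\xrightarrow{d}(a,G_{[L]})$, with independent components in the limit. Thus $\mathcal D_{n,L}\xrightarrow{d}\mathcal D_L$ for each $L$. Together with (5.11) and Theorem 3.2 of Billingsley (1999), this completes the proof. □

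## References

Ahn, A. (2023). Extremal singular values of random matrix products and Brownian motion on GL(N, C). *Probab. Theory Related Fields* **187**.

Akemann, G., Burda, Z. and Kieburg, M. (2019). From integrable to chaotic systems: Universal local statistics of Lyapunov exponents. *Europhys. Lett.* **126** 40001.

Akemann, G., Burda, Z. and Kieburg, M. (2020). Universality of local spectral statistics of products of random matrices. *Phys. Rev. E* **102** 052134.

Billingsley, P. (1999). *Convergence of Probability Measures*, 2nd ed. New York: Wiley.

Bordenave, C., Chafaï, D. and García-Zelada, D. (2022). Convergence of the spectral radius of a random matrix through its characteristic polynomial. *Probab. Theory Related Fields* **182** 1163–1181.

Guionnet, A., Huang, J. and Wang, X. (2026). Bulk universality for polynomials of Wigner matrices. arXiv:2612.10014.

Hanin, B. and Jiang, T. (2025). Global universality of singular values in products of many large random matrices. Preprint.

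Hanin, B. and Nica, M. (2020). Products of many large random matrices and gradients in deep neural networks. *Comm. Math. Phys.* **376** 287–322.

Horváth, L. and Kokoszka, P. (2008). Sample autocovariances of long-memory time series. *Bernoulli* **14** 405–418.

Jacod, J. and Shiryaev, A.N. (2003). *Limit Theorems for Stochastic Processes*, 2nd ed. Berlin: Springer.

Jakubowski, A., Mémin, J. and Pagès, G. (1989). Convergence en loi des suites d'intégrales stochastiques sur l'espace $\mathbb D^1$ de Skorokhod. *Probab. Theory Related Fields* **81** 111–137.

Jiang, T. and Qi, Y. (2017). Spectral radii of large non-Hermitian random matrices. *J. Theoret. Probab.* **30** 326–364.

Kurtz, T.G. and Protter, P. (1991). Weak limit theorems for stochastic integrals and stochastic differential equations. *Ann. Probab.* **19** 1035–1070.

Lee, J.O. and Yin, J. (2014). A necessary and sufficient condition for edge universality of Wigner matrices. *Duke Math. J.* **163** 117–173.

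Li, M.B., Nica, M. and Roy, D.M. (2022). The neural covariance SDE: Shaped infinite depth-and-width networks at initialization. *Adv. Neural Inf. Process. Syst.* **35**.

Liu, D.-Z., Wang, D. and Wang, Y. (2023). Lyapunov exponent, universality and phase transition for products of random matrices. *Comm. Math. Phys.* **399** 1811–1855.

Newman, C.M. (1986). The distribution of Lyapunov exponents: Exact results for random matrices. *Comm. Math. Phys.* **103** 121–126.

Tao, T. and Vu, V. (2010). Random matrices: The distribution of the smallest singular values. *Geom. Funct. Anal.* **20** 260–297.
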